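\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbU}{\mathbb{U}}
\newcommand{\bbV}{\mathbb{V}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}_+}
\newcommand{\mbp}{\mathbf{p}}
\newcommand{\mbc}{\mathbf{c}}
\newcommand{\wt}{\widetilde}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\rm\bf Remark}

\title[Essential projective flows via holonomy reduction]{Essential projective flows on closed curved manifolds via holonomy reduction}
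\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The projective Lichnerowicz problem for general connections asks whether a closed projective manifold must be flat if its automorphisms preserve no connection in the projective class. We show that the answer is negative in every dimension $n\geq 4$. The manifold $T^2\times S^{n-2}$ carries a smooth projective structure, curved on a dense open set, with a flow of automorphisms that preserves no continuous linear connection at all. For $n\geq 5$ the simple group $\SL(n-3,\R)$ acts with the same property. In dimension $3$ we give examples of any finite degree of differentiability.

The structures are built on the Thomas cone. A holonomy reduction divides the manifold into open curved orbits, on which an invariant connection has to meet conditions that are incompatible along their common projective infinity. Taking the cone to be an ambient metric, we also obtain closed curved conformal manifolds, in every signature $(p,q)$ with $p,q\geq 3$, with a conformal flow that preserves no Weyl connection.
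\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

A projective structure $\mbp$ on a manifold $M$ is a class of torsion-free connections with the same unparameterized geodesics. We call a group of automorphisms of $(M,\mbp)$ \emph{essential} if it preserves no connection in $\mbp$. The basic example is $\SL(n+1,\R)$ acting on the sphere $S^n$. A principle going back to Lichnerowicz holds that, on a closed manifold, such an excess of symmetry should leave no room for curvature. Our aim is to show that this fails in projective geometry, and to explain the failure in terms of holonomy reduction and projective compactification.

There is much evidence for the principle when $\mbp$ contains a Levi-Civita connection. On a closed Riemannian manifold that does not have constant positive curvature, every projective vector field is affine, by Matveev's theorem \cite{Matveev}, and the affine group has finite index in the projective group, by Zeghib's \cite{Zeghib}. For indefinite metrics see \cite{KM,MM} and the Lorentzian theorem of Bolsinov, Matveev and Rosemann \cite{BMR}. For a general connection, a result going back to Nagano and Ochiai \cite{NO} gives flatness near any point at which a nonzero projective vector field has vanishing $1$-jet. The survey \cite{Melnick} describes this circle of questions. Without a metric, the question takes the following form.

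\begin{problem}
Let $(M,\mbp)$ be a closed connected projective manifold with an essential group of automorphisms. Must $\mbp$ be projectively flat?
\end{problem}

We answer it in the negative. Here $T^2$ is the $2$-torus, and smooth means $C^\infty$.

\begin{theorem}\label{main}
For each $n\geq 4$, the manifold $M=T^2\times S^{n-2}$ has a smooth projective structure $\mbp$ and a flow $\varphi_t$ of automorphisms of $\mbp$ with the following properties.
\begin{enumerate}
\item The projective Weyl tensor is nonzero at every point outside a closed embedded hypersurface. In particular no nonempty open subset of $M$ is projectively flat.
\item For each $t\neq 0$, the map $\varphi_t$ preserves no continuous linear connection on $M$.
\end{enumerate}
If $n\geq 5$, then $\SL(n-3,\R)$ also acts by automorphisms of $\mbp$ and preserves no continuous linear connection.
\end{theorem}

\noindent The connections excluded here need not lie in $\mbp$, and may have torsion. The theorem is proved in Section \ref{projsec}.

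The closest earlier work concerns a weaker condition, also called essentiality, namely that no \emph{scale} is preserved \cite{Alt}. A scale is a metric in the conformal case and a volume density in the projective case. Frances \cite{Frances} found closed curved conformal manifolds with a flow preserving no scale, in every signature $(p,q)$ with $p,q\geq 2$, and so answered a question of D'Ambra and Gromov \cite{DG}. Further examples are due to Case, Curry and Matveev in CR geometry \cite{CCM}, to Cort\'es and Leistner in conformal geometry \cite{CL}, and to Erickson for many parabolic geometries of higher rank \cite{Erickson}.

The two conditions are quite different. Frances's manifolds are quotients of $\R^n\setminus\{0\}$ by a homothety of a curved metric, and his flows consist of homotheties. The Levi-Civita connection therefore descends to an invariant connection on the quotient, although the metric does not. We know of no earlier closed curved example, projective or conformal, without an invariant connection. Our method gives conformal examples too.

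\begin{theorem}\label{conf}
Let $p,q\geq 3$ and $n=p+q$. Then $T^2\times S^{n-2}$ has a smooth conformal structure $\mbc$ of signature $(p,q)$, with Weyl tensor nonzero outside a closed embedded hypersurface, and a conformal flow $\varphi_t$ such that no $\varphi_t$ with $t\neq 0$ preserves a continuous linear connection. In particular the flow preserves no Weyl connection.
\end{theorem}

Our approach comes from the work of Gover, Panai and Willse on nearly K\"ahler geometry and $(2,3,5)$-distributions \cite{GPW}, which builds on the theory of curved orbits of \v{C}ap, Gover and Hammerl \cite{CGH}. There, one projective structure with reduced holonomy induces different geometries on two open sets, and a separating hypersurface is the projective infinity of both. The whole configuration is handled on the Thomas cone, which is identified with a Fefferman--Graham ambient metric when a tractor metric is parallel.

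For us, the point is that the canonical connections on the open sets are singular at infinity, while the projective structure is smooth there. We arrange a flow whose dynamics force any invariant connection to share one component with the canonical connection on each side. These two conditions contradict each other on the hypersurface. The identification of the two cones then shows that the conformal examples are themselves projective infinities.

\begin{theorem}\label{einstein}
Let $p,q\geq 3$ and $n=p+q$. There are a smooth projective structure on $K=T^2\times S^{n-1}$, a flow $\varphi_t$ of automorphisms, and an invariant decomposition $K=K_+\cup K_0\cup K_-$, such that:
\begin{itemize}
\item On the open sets $K_\pm$ the projective class contains the Levi-Civita connection of a $\varphi_t$-invariant Einstein metric $g_\pm$ with $\Ric=\pm n\,g_\pm$. These metrics are projectively compact of order $2$.
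\item The hypersurface $K_0$, with its induced conformal structure and flow, is the manifold of Theorem \ref{conf}.
\item The projective Weyl tensor is nonzero on a dense open set, and no $\varphi_t$ with $t\neq 0$ preserves a continuous linear connection on $K$.
\end{itemize}
\end{theorem}

\noindent Thus the answer to the Problem remains negative for structures that are metric, and even Einstein, away from a hypersurface. Theorems \ref{conf} and \ref{einstein} are proved in Section \ref{ambsec}. In dimension $3$ we obtain a weaker result, proved in Section \ref{threesec}.

\begin{theorem}\label{three}
For each integer $k\geq 1$ there is a torsion-free connection of class $C^k$ on $S^1\times S^2$ that is not projectively flat, with a smooth projective flow $\varphi_t$ such that no $\varphi_t$ with $t\neq 0$ preserves a continuous linear connection.
\end{theorem}

We do not decide the Problem for $C^\infty$ structures in dimension $3$, and we do not treat surfaces. Nor do we decide it for real-analytic structures: in our smooth examples the curvature vanishes to infinite order along a hypersurface. The results do not contradict the Lichnerowicz conjecture for metrics defined on the whole of a closed manifold.

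Two further ingredients have precedents. The flat manifolds that we deform are quotients by abelian groups of linear maps, in the spirit of Benoist's projective manifolds with nilpotent holonomy \cite{Benoist}. The device of adding to a flat structure a nilpotent term that is invariant under both the covering group and the flow is that of \cite{Frances}.

Section \ref{conesec} collects what we need about cones. Section \ref{modelsec} constructs the flat models and proves that their flows preserve no connection. Since this property does not refer to a geometric structure, it then remains only to add curvature invariantly. Tractor theory guides the construction, but the proofs are direct and do not depend on the results cited above.

\section{Preliminaries on cones}\label{conesec}

\subsection{Projective structures from cones}

Let $\bbV$ be a real vector space, $\pa$ its flat connection, and $X$ its Euler vector field. We identify endomorphisms of $\bbV$ with linear vector fields, so that $X$ is the identity. Let $\Omega\subset\bbV\setminus\{0\}$ be open and invariant under the group $\R_+$ of dilations. Its ray projectivization $\PP(\Omega)=\Omega/\R_+$ has the flat projective structure $\mbp_0$, whose geodesics are the traces of $2$-planes.

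\begin{definition}
A section $\Gamma$ of $S^2T^*\Omega\otimes T\Omega$ is \emph{conical} if it is invariant under dilations and $\Gamma(X,\cdot)=0$.
\end{definition}

A conical tensor descends to a tensor $\underline\Gamma$ of the same type on $\PP(\Omega)$, and so determines a projective structure
\[
\mbp_\Gamma:=\{\nabla+\underline\Gamma:\nabla\in\mbp_0\}.
\]
A linear map preserving $\Omega$ and $\Gamma$ induces an automorphism of $\mbp_\Gamma$.

\begin{lemma}\label{section}
Let $\Sigma\subset\Omega$ be a hypersurface transverse to $X$, identified locally with $\PP(\Omega)$. The connection on $\Sigma$ obtained by projecting $\pa+\Gamma$ along $X$ belongs to $\mbp_\Gamma$.
\end{lemma}

\begin{proof}
If $\Gamma=0$, a geodesic $c$ of the projected connection satisfies $c''\in\R c$, so it stays in a $2$-plane. Adding $\Gamma$ to $\pa$ adds $\underline\Gamma$ to the projected connection.
\end{proof}

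When $\pa+\Gamma$ is Ricci-flat and preserves the constant volume form, $(\Omega,\pa+\Gamma)$ is the Thomas cone of $\mbp_\Gamma$, and its parallel tensors are the parallel tractors; see \cite[\S6.2]{GPW}. This is how holonomy reductions will appear.

\subsection{Connections and connection forms}

A linear connection induces a connection on densities. On a cone this reads as follows.

\begin{lemma}\label{form}
Let $C\to Q$ be a principal $\R_+$-bundle with fundamental vector field $X$. Suppose that $C$ has a smooth positive density $\nu$ that is homogeneous of degree $d\neq 0$. Then each continuous linear connection $\nabla$ on $Q$ determines a continuous $\R_+$-invariant $1$-form $\theta$ on $C$ with
\[
\theta(X)=1 .
\]
If a bundle automorphism of $C$ multiplies $\nu$ by a constant, and the induced map of $Q$ preserves $\nabla$, then the automorphism preserves $\theta$.
\end{lemma}

\begin{proof}
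For $P\in C$, inserting $X$ into $\nu_P$ gives a positive density $j(P)$ on the tangent space of $Q$ below $P$. Since $j(\lambda P)=\lambda^dj(P)$, the map $j$ identifies $C$ with the bundle of positive densities on $Q$. Now $\nabla$ induces a principal connection form on that bundle, and we let $\theta$ be $1/d$ times its pullback. Under $j$, an automorphism as in the statement is the natural lift of the induced map of $Q$, followed by a constant dilation. Both preserve the connection form.
\end{proof}

\section{The models}\label{modelsec}

\subsection{A commuting family of linear maps}

We treat the projective and conformal models together, and call them cases (P) and (C). Let $\bbU=\R^4$, with coordinates $(x_0,x_1,a,b)$, and let $\bbV=\bbU\oplus\bbF$, where $\bbF$ is as follows.
\begin{itemize}
\item[(P)] $\bbF=\R^{n-3}$, with coordinate $z$, where $n\geq 4$.
\item[(C)] $\bbF=\bbU^*\oplus\R^{p-3,q-3}$, with coordinates $(\xi_0,\xi_1,\xi_a,\xi_b,z)$, where $p,q\geq 3$ and $n=p+q$.
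\end{itemize}
In case (C), $\bbV$ carries the quadratic form
\begin{equation}\label{tau}
\tau=2(x_0\xi_0+x_1\xi_1)+2(a\xi_a+b\xi_b)+\langle z,z\rangle
\end{equation}
of signature $(p+1,q+1)$.

Consider the commuting endomorphisms
\[
E=x_0\pa_{x_0}+x_1\pa_{x_1},\qquad N=x_1\pa_{x_0},\qquad A=a\pa_a,\qquad B=b\pa_b
\]
of $\bbU$. Extend them to $\bbV$ by the dual Lie algebra action on $\bbU^*$ and by zero on the $z$-factor. Let $D$ be the endomorphism that is $0$ on $\bbU$, $1$ on the $z$-factor, and $2$ on $\bbU^*$. These five endomorphisms commute, and $X=E+A+B+D$. We put
\begin{gather*}
L(\alpha,\beta,\gamma):=\alpha E+\beta(A+D-N)+\gamma(B+N),\\
h(\alpha,\beta,\gamma):=\exp L(\alpha,\beta,\gamma),\qquad \varphi_t:=\exp(tD).
\end{gather*}
The maps $h(\alpha,\beta,\gamma)$ form a group $H\cong\R^3$. It contains the dilations, because $L(1,1,1)=X$. Throughout we write
\[
s:=\gamma-\beta .
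\]
Then $h(\alpha,\beta,\gamma)\varphi_t$ acts by
\begin{equation}\label{action}
\begin{gathered}
(x_0,x_1)\mapsto e^\alpha(x_0+sx_1,\,x_1),\qquad a\mapsto e^\beta a,\qquad b\mapsto e^\gamma b,\qquad z\mapsto e^{\beta+t}z,\\
(\xi_0,\xi_1)\mapsto e^{2\beta-\alpha+2t}(\xi_0,\,\xi_1-s\xi_0),\qquad
\xi_a\mapsto e^{\beta+2t}\xi_a,\qquad \xi_b\mapsto e^{2\beta-\gamma+2t}\xi_b,
\end{gathered}
\end{equation}
where the second line is absent in case (P). In case (C) this map multiplies each of the three summands of \eqref{tau} by $e^{2\beta+2t}$.

We write a point of $\bbV$ as $(x,b,y)$, where $x=(x_0,x_1)$ and $y$ consists of $a$ and all the coordinates on $\bbF$. The group $H$ preserves this splitting. We write $y\cdot y'$ and $|y|$ for the \emph{Euclidean} inner product and norm in these coordinates.

\begin{lemma}\label{positive}
We have $L(0,1,1)y\cdot y\geq|y|^2$. If $s=-1$, $\alpha\leq 1$ and $\gamma\geq 0$, then $L(\alpha,\beta,\gamma)y\cdot y\geq\frac12|y|^2$.
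\end{lemma}

\begin{proof}
By \eqref{action}, the diagonal entries of $L(\alpha,\beta,\gamma)$ on the $y$-space are among $\beta$, $2\beta-\alpha$ and $2\beta-\gamma$. These are at least $1$ in both situations. The only other contribution to $Ly\cdot y$ is $-s\xi_0\xi_1$, which is at least $-\frac12|s|\,|y|^2$.
\end{proof}

\subsection{A compact slice}

Define
\begin{equation}\label{slice}
S:=\{x_0=1,\quad 2b^2=1+x_1,\quad 2|y|^2=1-x_1\}\subset\bbV .
\end{equation}
This is the graph of $x=(1,2b^2-1)$ over the unit sphere $b^2+|y|^2=1$. So it is a sphere of codimension $3$ in $\bbV$, on which $|x_1|\leq 1$.

\begin{proposition}\label{sliceprop}
The map $H\times S\to\bbV$, $(h,P)\mapsto hP$, is a diffeomorphism onto an open set $\Omega$. The flow of any endomorphism that commutes with $H$ preserves $\Omega$.
\end{proposition}

\begin{proof}
We first show that the map is a local diffeomorphism. By equivariance and a count of dimensions, it suffices to show that if $L=L(\alpha,\beta,\gamma)$ is tangent to $S$ at some point, then $\alpha=\beta=\gamma=0$. Differentiating \eqref{slice} along $L$ gives
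\begin{equation}\label{tangent}
\alpha+sx_1=0,\qquad 4\gamma b^2=\alpha x_1,\qquad 4\,Ly\cdot y=-\alpha x_1 .
\end{equation}
If $s=0$, then $\alpha=0$ and $\gamma=\beta$. Adding the last two equations gives $\beta\,(b^2+L(0,1,1)y\cdot y)=0$, so $\beta=0$ by Lemma \ref{positive}.

If $s\neq 0$, we may rescale $L$ so that $s=-1$. Then $\alpha=x_1\leq 1$ and $4\gamma b^2=x_1^2$. Here $b\neq 0$, since $b=0$ would give $x_1=-1$. Hence $\gamma\geq 0$, and Lemma \ref{positive} yields
\[
4\,Ly\cdot y+\alpha x_1\geq 2|y|^2+x_1^2=1-x_1+x_1^2>0 ,
\]
contrary to \eqref{tangent}.

For injectivity, suppose that $h=h(\alpha,\beta,\gamma)$ takes $(x,b,y)\in S$ to $(x',b',y')\in S$. We must show that $\alpha=\beta=\gamma=0$. Exchanging the two points if necessary, we may assume that $s\leq 0$. From $x_0=x_0'=1$ we get $e^\alpha(1+sx_1)=1$. As $x_1'=e^\alpha x_1$, it follows that
\begin{equation}\label{inj}
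e^\alpha=1-sx_1',\qquad x_1'-x_1=-s\,e^\alpha x_1^2\geq 0 .
\end{equation}
If $s=0$, then $\alpha=0$ and $h=h(0,\beta,\beta)$. By Lemma \ref{positive}, $b^2+|y|^2$ increases strictly along the flow of $L(0,1,1)$, so $\beta=0$.

Suppose that $s<0$. If $b=0$ then $b'=0$ and $x_1'=x_1=-1$. If $y=0$ then $y'=0$ and $x_1'=x_1=1$. Both contradict \eqref{inj}, so $b\neq0$ and $y\neq 0$. By \eqref{slice} and \eqref{inj} we have $|b'|\geq|b|$ and $|y'|\leq|y|$. The former gives $\gamma\geq 0$. Also $e^\alpha\leq 1+|s|$, so $\alpha\leq|s|$. Lemma \ref{positive} thus applies to $L(\alpha,\beta,\gamma)/|s|$, and gives $|y'|\geq e^{|s|/2}|y|>|y|$. This is a contradiction.

Finally, an endomorphism commuting with $H$ restricts to an $H$-invariant vector field on $\Omega\cong H\times S$. Since $S$ is compact, its integral curves in $\Omega$ exist for a uniform time. So it is complete on $\Omega$.
\end{proof}

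By \eqref{action} and \eqref{slice},
\begin{equation}\label{halfline}
x_0>0\quad\text{at every point of $\Omega$ at which $x_1=0$.}
\end{equation}
In particular $x\neq 0$ on $\Omega$. This one-sidedness is what will allow us to add curvature.

We have $H=\R_+\times H_0$, where $H_0\cong\R^2$ consists of the elements of determinant $1$. In case (C), $H_0$ is the subgroup $\beta=0$, and it preserves $\tau$. Fix a lattice $\Lambda\subset H_0$, and set
\[
C:=\begin{cases}\Omega&\text{in case (P)},\\ \Omega\cap\{\tau=0\}&\text{in case (C)},\end{cases}
\qquad\qquad M:=C/(\R_+\times\Lambda).
\]
The flow $\varphi_t$ preserves $C$ and descends to $M$, where we denote it by the same symbol.

\begin{lemma}\label{topology}
In both cases $M$ is diffeomorphic to $T^2\times S^{n-2}$.
\end{lemma}

\begin{proof}
By Proposition \ref{sliceprop}, $M\cong(H_0/\Lambda)\times(S\cap C)$. This settles case (P).

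In case (C), $S\cong S^{n-1}$. For $\lambda\in[0,1]$, let $\tau_\lambda$ be obtained by multiplying the last two summands of \eqref{tau} by $\lambda$. Since $x\neq0$, the form $d\tau_\lambda$ vanishes nowhere on $\Omega$. At a zero of $\tau_\lambda$ it annihilates the $H$-orbit. Hence $0$ is a regular value of $\tau_\lambda|_S$ for every $\lambda$, and the compact zero sets are all diffeomorphic. For $\lambda=0$ the zero set is given by $\xi_0+(2b^2-1)\xi_1=0$. Rotating the $(\xi_0,\xi_1)$-plane through an angle depending on $b$ takes it to an equator.
\end{proof}

\subsection{The dynamics on the two sides}

Write $C_\pm:=C\cap\{\pm x_1>0\}$, and put
\[
Y:=A+B\quad\text{in case (P)},\qquad Y:=A+B+\tfrac12D\quad\text{in case (C)}.
\]
The vector fields $N$ and $Y$ are tangent to $C$, and invariant under $H$ and $\varphi_t$.

\begin{lemma}\label{limits}
For each $P$ in a dense subset of $C_-$ there are $h_t\in H$ such that $h_t\varphi_tP$ converges, as $t\to+\infty$, to a point of $C$ at which $Y$ vanishes. The same holds with $C_+$ and $N$ in place of $C_-$ and $Y$.
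\end{lemma}

\begin{proof}
In case (P) set $m=1$ and consider the points with $b\neq0$ and $z\neq 0$. In case (C) set $m=2$ and consider those with $b\neq0$ and $\xi_a\neq 0$. These points are dense in $C_\pm$; in case (C) this is because $\tau=0$ can be solved there for $\xi_1$. Since $\tau=0$ is a closed condition, it is enough to show that the limits below lie in $\Omega$.

Let $P\in C_-$, and take $h_t=h(0,-mt,-mt)$. By \eqref{action}, $h_t\varphi_t$ fixes $x$. It also fixes $z$ in case (P), and $(\xi_a,\xi_b)$ in case (C). All other coordinates tend to $0$, and $Y$ vanishes at the limit. Since $x_1<0$, some element of $H$ moves the limit to a point with $x=(1,-1)$, $b=0$ and $y\neq0$. An element $h(0,\beta,\beta)$ then makes $|y|=1$, and this gives a point of $S$.

Let $P\in C_+$, and for large $t$ take
\[
h_t=h\bigl(-\log(x_0+mtx_1),\,-mt,\,0\bigr).
\]
Then $s=mt$, and the $x$-component of $h_t\varphi_tP$ is $(1,x_1/(x_0+mtx_1))$, which tends to $(1,0)$. The coordinate $b$ is fixed, as is $z$ in case (P) and $\xi_a$ in case (C). All other coordinates are $O(t^2e^{-t})$. So $N$ vanishes at the limit. An element $h(0,\beta,\gamma)$ moves the limit to a point with $x=(1,0)$ and $b^2=|y|^2=\frac12$, which lies in $S$.
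\end{proof}

The next proposition is the obstruction on which the main theorems rest.

\begin{proposition}\label{obstruction}
Let $\theta$ be a continuous $1$-form on $C$ that is invariant under $\R_+\times\Lambda$. Suppose that the functions $\theta(Y)$ and $\theta(N)$ are invariant under $\varphi_t$ for some $t\neq0$. Then $\theta(X)$ vanishes at some point.
\end{proposition}

\begin{proof}
We may assume that $t>0$. Let $P\in C_-$ be as in Lemma \ref{limits}, with limit $P_\infty$. Since $H/(\R_+\times\Lambda)$ is compact, along some sequence of integers $j\to\infty$ we can write $h_{jt}=k_j\lambda_j$, with $\lambda_j\in\R_+\times\Lambda$ and $k_j\to k\in H$. The function $\theta(Y)$ is invariant under $\lambda_j$ and $\varphi_{jt}$, so
\[
\theta(Y)(P)=\theta(Y)(\lambda_j\varphi_{jt}P)\longrightarrow\theta(Y)(k^{-1}P_\infty).
\]
The right-hand side is $0$, because the zero set of $Y$ is $H$-invariant. The same argument applies to $N$. By continuity,
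\begin{equation}\label{twosides}
\theta(Y)=0\ \text{ on }C_-,\qquad\qquad \theta(N)=0\ \text{ on }C_+ .
\end{equation}

Let $P_0\in\bbU$ be the point with $x=(1,0)$ and $a=b=1/\sqrt2$. It lies in $S$, and in case (C) the form $\tau$ vanishes on $\bbU$. So $C$ contains a neighborhood of $P_0$ in $\bbU$. Along $\bbU$ we have $Y=a\pa_a+b\pa_b$ and $N=x_1\pa_{x_0}$. Approaching $P_0$ within $\bbU$ from either side, we deduce from \eqref{twosides} that
\[
\theta(a\pa_a+b\pa_b)=0\qquad\text{and}\qquad\theta(\pa_{x_0})=0\qquad\text{at }P_0 .
\]
But $X=\pa_{x_0}+a\pa_a+b\pa_b$ at $P_0$.
\end{proof}

\begin{corollary}\label{noconn}
In both cases, no $\varphi_t$ with $t\neq0$ preserves a continuous linear connection on $M$.
\end{corollary}

\begin{proof}
In case (P) let $\nu$ be the Lebesgue density. In case (C) let it be the quotient of the Lebesgue density by $|d\tau|$, which is a density on $C$. It is homogeneous of degree $n+1$ or $n$, respectively, and each of the maps \eqref{action} multiplies it by a constant.

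A $\varphi_t$-invariant connection on $M$ lifts to a connection on $C/\R_+$ that is invariant under $\Lambda$ and $\varphi_t$. Lemma \ref{form} gives a form $\theta$ that is invariant under $\R_+\times\Lambda$ and $\varphi_t$, with $\theta(X)=1$. This contradicts Proposition \ref{obstruction}.
\end{proof}

\section{Curved projective structures on the model}\label{projsec}

\subsection{Two flat functions}

Where $x_1\neq 0$ put $u:=x_0/x_1$, and define functions on $\Omega$ by
\[
f_+:=\begin{cases}e^{-u}&\text{if }x_1>0,\\0&\text{if }x_1\leq0,\end{cases}
\qquad\qquad
f_-:=\begin{cases}0&\text{if }x_1\geq0,\\e^{u}&\text{if }x_1<0.\end{cases}
\]

\begin{lemma}\label{flat}
The tensors $\omega_\pm:=f_\pm\,du\otimes du$, extended by zero across $x_1=0$, are smooth on $\Omega$. They satisfy
\[
\omega_\pm(X,\cdot)=0,\qquad h(\alpha,\beta,\gamma)^*\omega_\pm=e^{\pm(\beta-\gamma)}\omega_\pm,\qquad\varphi_t^*\omega_\pm=\omega_\pm .
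\]
\end{lemma}

\begin{proof}
Where it is nonzero, $f_\pm$ equals $e^{-x_0/|x_1|}$. By \eqref{halfline}, $x_0$ is bounded below by a positive constant near any point of $\Omega$ with $x_1=0$. So $f_\pm/x_1^4$ extends smoothly by zero, and $x_1^2\,du=x_1dx_0-x_0dx_1$ is smooth. The identities hold because $u$ is invariant under dilations and $\varphi_t$, while $h(\alpha,\beta,\gamma)^*u=u+\gamma-\beta$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

We work in case (P).

\begin{proof}[Proof of Theorem \ref{main}]
Define
\begin{equation}\label{Gamma}
\Gamma:=\omega_+\otimes b\,\pa_a+\omega_-\otimes a\,\pa_b .
\end{equation}
Pulling back by $h(\alpha,\beta,\gamma)$ multiplies $b\,\pa_a$ by $e^{\gamma-\beta}$ and $a\,\pa_b$ by $e^{\beta-\gamma}$. By Lemma \ref{flat}, $\Gamma$ is therefore smooth, $H$-invariant and conical. So $\mbp_\Gamma$ descends to a smooth projective structure $\mbp$ on $M\cong T^2\times S^{n-2}$.

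The connected group $\GL^+(\bbF)$ acts on the $z$-factor and commutes with $H$. It preserves $\Omega$ by Proposition \ref{sliceprop}, and it preserves $\Gamma$ because \eqref{Gamma} does not involve $z$. Hence it acts by automorphisms of $(M,\mbp)$. It contains the flow $\varphi_t$, and property (2) is Corollary \ref{noconn}.

The equation $x_1=0$ defines a closed embedded hypersurface $M_0\subset M$. To compute the curvature elsewhere, we apply Lemma \ref{section} to the hyperplane $x_1=1$, with affine coordinates $(u,a,b,z)$. The resulting connection $\nabla^+$ has just one nonzero Christoffel symbol, given by
\[
\nabla^+_{\pa_u}\pa_u=e^{-u}b\,\pa_a .
\]
Its curvature is
\[
R(v,w)=e^{-u}(db\wedge du)(v,w)\;\pa_a\otimes du .
\]
This is nowhere zero and its Ricci contraction vanishes, so it equals the projective Weyl tensor. On the hyperplane $x_1=-1$ we obtain in the same way a Ricci-flat connection $\nabla^-$ with curvature $e^{u}(da\wedge du)\,\pa_b\otimes du$. This proves (1).

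Finally let $n\geq5$, and suppose that $\SL(\bbF)$ preserves a continuous linear connection on $M$. The form $\theta$ of Lemma \ref{form} is then invariant under $\R_+\times\Lambda$ and $\SL(\bbF)$. So are the functions $\theta(Y)$ and $\theta(N)$, because $Y$ and $N$ commute with these groups. Since $\dim\bbF\geq2$, the group $\SL(\bbF)$ is transitive on $\bbF\setminus\{0\}$, and each orbit of the flow lies in an orbit of $\SL(\bbF)$. The two functions are therefore $\varphi_t$-invariant. As $\theta(X)=1$, this contradicts Proposition \ref{obstruction}.
\end{proof}

\begin{remark}
The covector $dx_1$ is parallel for $\pa+\Gamma$, and $\Lambda$ multiplies it by positive constants. It thus gives a parallel ray of cotractors on $M$, that is, a holonomy reduction. The curved orbits are the sets $M_+$, $M_0$, $M_-$ determined by the sign of $x_1$. The canonical connections on $M_\pm$ are the Ricci-flat connections $\nabla^\pm$, and $M_0$ is their projective infinity. Their connection form is $dx_1/x_1$, which annihilates both $Y$ and $N$. So \eqref{twosides} says that an invariant connection must agree with $\nabla^-$ in the direction $Y$, and with $\nabla^+$ in the direction $N$.
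\end{remark}

\begin{remark}
The obstruction is global. The invariant open sets $\{x_1\neq0\}$ and $\{b\neq0\}$ cover $M$. Each carries a $\GL^+(\bbF)$-invariant connection in $\mbp$, obtained from the hyperplanes $|x_1|=1$ and $|b|=1$, respectively. Hence no local study of fixed points, such as that of \cite{NO}, can detect that the flow is essential.
\end{remark}

\section{Ambient metrics and Klein--Einstein structures}\label{ambsec}

\subsection{A Ricci-flat cone}

We now work in case (C). Write $\zeta=(a,b,\xi_a,\xi_b,z)$, and let
\[
\kappa:=2\,da\,d\xi_a+2\,db\,d\xi_b+\langle dz,dz\rangle
\]
be the flat metric in these variables. On $\Omega$ define
\begin{equation}\label{ambient}
\wt g:=2\,dx_0\,d\xi_0+2\,dx_1\,d\xi_1+\kappa+b\,\xi_a\,\omega_++a\,\xi_b\,\omega_- .
\end{equation}
Away from $x_1=0$ this is an ambient metric of a plane wave; compare \cite{FG,LN}.

\begin{proposition}\label{ambprop}
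The tensor $\wt g$ is a smooth Ricci-flat metric of signature $(p+1,q+1)$, whose curvature is nonzero wherever $x_1\neq0$. It satisfies
\[
(h(\alpha,\beta,\gamma)\varphi_t)^*\wt g=e^{2\beta+2t}\,\wt g,\qquad \wt g(X,\cdot)=\tfrac12d\tau,\qquad\wt\nabla X=\id .
\]
\end{proposition}

\begin{proof}
Smoothness and the first two identities follow from Lemma \ref{flat} and \eqref{action}. For example, $b\,\xi_a$ is multiplied by $e^{\gamma+\beta+2t}$ and $\omega_+$ by $e^{\beta-\gamma}$.

The tensor \eqref{ambient} has the form
\begin{equation}\label{pp}
2\sum_i dx_i\,d\xi_i+\kappa+\sum_{i,j}F_{ij}(x,\zeta)\,dx_i\,dx_j .
\end{equation}
Any such tensor is nondegenerate, with determinant and signature independent of $F$. Let $I,J$ label the coordinates $\zeta$. No nonzero Christoffel symbol of \eqref{pp} has an upper index $x_i$ or a lower index $\xi_i$. The only ones with an upper index $I$ are $\Gamma^I_{ij}=-\frac12\kappa^{IJ}\pa_JF_{ij}$, where $i,j$ refer to $x_i,x_j$. It follows that
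\begin{equation}\label{ppcurv}
R_{Ji}{}^I{}_j=-\tfrac12\kappa^{IK}\pa_J\pa_KF_{ij},\qquad\Ric=-\tfrac12\sum_{i,j}(\Delta_\kappa F_{ij})\,dx_i\,dx_j .
\end{equation}
The functions $b\,\xi_a$ and $a\,\xi_b$ are $\kappa$-harmonic and have nonzero Hessians. This gives the assertions about curvature.

Finally, $\mathcal L_X\wt g=2\wt g$ and $\wt g(X,\cdot)$ is closed. So the symmetric part of $\wt\nabla X$ is the identity and its skew part is zero.
\end{proof}

\subsection{The zero locus}

\begin{proof}[Proof of Theorem \ref{conf}]
By Proposition \ref{ambprop}, $X$ is a null normal of the hypersurface $C=\{\tau=0\}$. The restriction of $\wt g$ to $C$ thus has kernel $\R X$, and it is homogeneous of degree $2$. So it defines a conformal structure of signature $(p,q)$ on $C/\R_+$. This is invariant under $H$ and $\varphi_t$, and descends to a $\varphi_t$-invariant conformal structure $\mbc$ on $M\cong T^2\times S^{n-2}$. Corollary \ref{noconn} gives the assertion about connections.

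On the section $x_1=\pm1$ of $C$ we may use $(x_0,\xi_0,\zeta)$ as coordinates, and $u=\pm x_0$. The induced metrics, which represent $\mbc$, are respectively
\[
2\,dx_0\,d\xi_0+\kappa+e^{-x_0}b\,\xi_a\,dx_0^2\qquad\text{and}\qquad 2\,dx_0\,d\xi_0+\kappa+e^{-x_0}a\,\xi_b\,dx_0^2 .
\]
They have the form \eqref{pp}, with one index $i$. By \eqref{ppcurv} they are Ricci-flat with nowhere zero curvature. So the Weyl tensor of $\mbc$ is nonzero wherever $x_1\neq0$. The set $x_1=0$ is a closed embedded hypersurface of $M$, since $d\tau$ and $dx_1$ are independent on $\Omega$.
\end{proof}

\subsection{The open curved orbits}

Following \cite[\S6.2]{GPW}, we now regard the ambient space itself as a Thomas cone. Recall from \cite{CG} that a connection is \emph{projectively compact of order $2$} along a boundary hypersurface if its projective change by $dr/(2r)$ extends smoothly to the boundary, where $r$ is a defining function.

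\begin{proof}[Proof of Theorem \ref{einstein}]
The tensor $\Gamma:=\wt\nabla-\pa$ is invariant under $H$ and $\varphi_t$, since these act by linear homotheties. It is conical because $\wt\nabla X=\id=\pa X$. So $\mbp_\Gamma$ descends to a $\varphi_t$-invariant projective structure on
\[
K:=\Omega/(\R_+\times\Lambda)\cong T^2\times S^{n-1}.
\]
Let $K_+$, $K_0$, $K_-$ be the subsets determined by the sign of $\tau=\wt g(X,X)$. Then $K_0=M$, with the conformal structure $\mbc$ induced by $\wt g$.

We identify $K_\pm$ with $\{\tau=\pm1\}/\Lambda$. Since $\Lambda$ acts by isometries, $\wt g$ induces a metric $g_\pm$ there. The vector field $X$ is a unit normal of $\{\tau=\pm1\}$. By Lemma \ref{section}, the Levi-Civita connection of $g_\pm$ therefore lies in the projective class. The flow on $K$ is also induced by the isometries $e^{-t}\varphi_t$ of $\wt g$, so it preserves $g_\pm$.

Where $\pm\tau>0$ we have $\wt g=\pm d\varrho^2+\varrho^2g_\pm$, with $\varrho=|\tau|^{1/2}$. By the Gauss equation, the curvature of $\wt g$ is the pullback of the difference between the curvature of $g_\pm$ and the tensor of constant curvature $\pm1$. Since $\wt g$ is Ricci-flat, $\Ric(g_\pm)=\pm n\,g_\pm$, and this difference is the projective Weyl tensor. By Proposition \ref{ambprop} it is nonzero wherever $x_1\tau\neq0$.

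Let $\Sigma$ be a local section of the cone through a point of $C$. Then $r=\tau|_\Sigma$ is a defining function for $K_0$, and $\{\tau=\pm1\}$ is obtained by dilating $\Sigma$ by the function $|r|^{-1/2}$. The connection that Lemma \ref{section} gives on $\Sigma$ is thus the projective change of the Levi-Civita connection of $g_\pm$ by $dr/(2r)$. It is smooth across $K_0$, so $g_\pm$ is projectively compact of order $2$.

Finally, suppose that $\varphi_t$, with $t\neq0$, preserves a continuous linear connection on $K$. Lemma \ref{form} gives a form $\theta$ on $\Omega$, invariant under $\R_+\times\Lambda$ and $\varphi_t$, with $\theta(X)=1$. Its pullback to $C$ contradicts Proposition \ref{obstruction}.
\end{proof}

\section{Examples in dimension three}\label{threesec}

When $n=3$ the factor $\bbF$ in case (P) is zero, and the flow is trivial. We replace the shear $N$ by a diagonal map. The functions $f_\pm$ are then replaced by a power, and this accounts for the loss of smoothness.

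\begin{proof}[Proof of Theorem \ref{three}]
On $\bbU$ consider the diagonal endomorphisms
\[
G=-x_0\pa_{x_0}+x_1\pa_{x_1}+2a\,\pa_a+(2k+8)\,b\,\pa_b,\qquad Z=a\,\pa_a+b\,\pa_b .
\]
Choose a smooth function $\chi$ on $[-\frac\pi4,\frac{5\pi}4]$ that equals $1$ on $[0,\pi]$, is monotone on each of the two remaining intervals, and has simple zeros at the endpoints. Then $\chi'(\psi)\sin2\psi\leq0$, with strict inequality at the endpoints. The set
\[
S':=\{x=(\cos\psi,\sin\psi),\quad a^2+b^2=\chi(\psi),\quad-\tfrac\pi4\leq\psi\leq\tfrac{5\pi}4\}
\]
is a smooth $2$-sphere in the cylinder $x_0^2+x_1^2=1$.

The vector field $G':=G+(\cos2\psi)X$ is tangent to the cylinder, and $G'\psi=\sin2\psi$. On $S'$ we have
\[
\mu:=G'(a^2+b^2-\chi)\geq2(a^2+b^2)-\chi'(\psi)\sin2\psi>0 .
\]
Hence $X$ and $G$ span a complement to $TS'$, and
\[
\R_+\times\R\times S'\to\bbU,\qquad(\lambda,\sigma,P)\mapsto\lambda\exp(\sigma G)P,
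\]
is a local diffeomorphism. We use it to pull back the flat structure, the Lebesgue density and all diagonal linear vector fields. This gives a flat projective structure on $M':=(\R/\mathbb Z)\times S'\cong S^1\times S^2$. Let $\varphi_t$ be the flow of $Z$, which is complete because $S'$ is compact.

Put $w=x_1/x_0$, and define
\[
\Gamma:=|w|^{k+1}\,dw\otimes dw\otimes a\,\pa_b
\]
over the cap $\{\psi<0\}$ of $S'$, and $\Gamma:=0$ elsewhere. Over the closed cap $x_0>0$, and $w$ is a defining function for its boundary. So $\Gamma$ is of class $C^k$. It is conical and invariant under $Z$. It is also invariant under $G$, since $w$ has weight $2$ and $2(k+3)+2-(2k+8)=0$. Adding $\underline\Gamma$ to a smooth connection in the flat class gives a $C^k$ connection on $M'$ for which $\varphi_t$ is projective. The computation in the proof of Theorem \ref{main}, now on the hyperplane $x_0=1$, shows that its Weyl tensor is nonzero over the cap.

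Suppose that $\varphi_t$, with $t\neq0$, preserves a continuous linear connection, and let $\theta$ be the form of Lemma \ref{form}. Then
\[
\theta(x_0\pa_{x_0}),\qquad\theta(x_1\pa_{x_1}),\qquad\theta(Z)
\]
are continuous $\varphi_t$-invariant functions on $M'$ with sum $1$. The flow projects to $S'$, where it is generated by $Z-cG'$ with $c=2(a^2+b^2)/\mu$. Thus
\[
\dot\psi=-c\,\sin2\psi ,
\]
and $c>0$ away from the two poles.

If $-\frac\pi4<\psi<0$, then $\psi\to-\frac\pi4$ in backward time, and $Z=0$ over that pole. As $M'$ is compact, it follows that $\theta(Z)=0$ in this region. If $0<\psi<\frac\pi2$, then $\psi\to0$ in forward time and $\psi\to\frac\pi2$ in backward time. Over these two circles $x_1\pa_{x_1}=0$ and $x_0\pa_{x_0}=0$, respectively, so the first two functions vanish in this region. By continuity all three functions vanish where $\psi=0$, which is a contradiction.
\end{proof}

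\end{document}
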